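\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{thr}{Theorem}\newtheorem{lem}{Lemma}\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}\newtheorem{fact}{Fact}
\newcommand\trm[1]{{\bf\em #1}}
\newcommand\Kt{\mathrm{Kt}}\newcommand\RK{R_{\Kt}}\newcommand\MKtP{\mathrm{MKtP}}
\newcommand\EXP{\mathrm{EXP}}\newcommand\BPP{\mathrm{BPP}}\newcommand\ZPP{\mathrm{ZPP}}
\newcommand\PSPACE{\mathrm{PSPACE}}\newcommand\BPTIME{\mathrm{BPTIME}}
\newcommand\bits{\{0,1\}}\newcommand\FF{\mathbb F}\newcommand\eq{\mathrm{eq}}
\newcommand\key{\mathrm{key}}\newcommand\up{\mathrm{up}}\newcommand\nxt{\mathrm{next}}
\newcommand\word{\mathrm{word}}\newcommand\Read{\mathrm{Read}}
\newcommand\qed{\hfill\rule{1.2ex}{1.2ex}}
\begin{document}
\title{Kt Is Complete for Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
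\maketitle

\begin{abstract}
Levin's complexity $\Kt$ charges a program for its length and for the logarithm of its running time. The set $\RK$ of strings of high $\Kt$ has long been known to be $\EXP$-complete under reductions that use advice or nondeterminism. Uniform probabilistic reductions were known to reach only $\PSPACE$. We prove that $\EXP=\ZPP^{\RK}$. With bounded error, any estimate of $\Kt$ to within an additive $O(\log n)$ suffices. The main step is a tight hierarchy theorem for sampling: for all large $L$ and all $a\le L$, time $2^aL^{O(1)}$ is enough to extend almost every $L$-bit string to a string of complexity above $L+a$.
\end{abstract}

\section{Introduction.}

How hard is it to tell whether a string has a short and fast program? For the complexity $\Kt$ of \cite{L84}, exhaustive search decides the set $\MKtP=\{(x,k):\Kt(x)\le k\}$ in exponential time. Allender, Buhrman, Kouck\'y, van Melkebeek and Ronneburger \cite{ABKMR} gave evidence that nothing much better is possible. They showed that $\RK=\{x:\Kt(x)\ge|x|/2\}$ is $\EXP$-complete under P/poly reductions and under NP reductions. Neither kind is an algorithm one can run: somebody has to supply the advice or the witness. For the space-bounded analogue they removed this help and obtained $\PSPACE$-completeness under ZPP reductions. For $\Kt$ their argument also yields only $\PSPACE$. Whether all of $\EXP$ reduces to $\RK$ in probabilistic polynomial time remained open.

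Later work came close from several sides. Hirahara \cite{Hir} found strong uniform reductions to Kolmogorov-random strings for measures that do not charge for time. Liu and Pass \cite{LP} showed that $\MKtP$ is hard for errorless average-case algorithms exactly when $\EXP\ne\BPP$. That relates two collapses, but does not make $\MKtP$ useful as an oracle. Unconditional lower bounds and relativization barriers for $\MKtP$ appear in \cite{Brandt,RS}.

The obstacle is the charge for time. An oracle that recognizes compressible strings helps one reconstruct any simple object, given about as many bits of advice as the object's complexity. If time is free, the truth table of a language in $\EXP$ costs $O(\log n)$ bits, and all advice strings can be tried. Under $\Kt$ it may cost $n$ bits or more.

There is a way to avoid paying. Suppose the optimal program for some string already runs for $2^a$ steps. Then a second computation of that length adds almost nothing to its cost. Such strings are deep in the sense of \cite{Bennett}. We need many of them, produced from random seeds, with depth controlled to within $O(\log n)$ bits, at every input length. The hierarchy theorem for sampling in \cite{Watson} holds only infinitely often. Direct diagonalization seems to require inverting the programs one diagonalizes against.

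Proposition~\ref{deep} supplies these strings without inverting anything. Its proof adapts the reduction of range avoidance to the linear ordering principle \cite{KP}. Theorem~\ref{main} then uses strings of depth $a$ to learn how to produce strings of depth $a+1$. After $n$ rounds it can read off a computation of length $2^n$. This gives
\[\EXP=\ZPP^{\RK}=\ZPP^{\MKtP}.\]

\section{Pseudorandomness Tools.}

\paragraph{Informal Overview.} Small-bias sets spread a property from a noticeable fraction of strings to almost all of them. Linear extractors compress a large set almost without loss, and their preimages are easy to list. A test that tells true values of a function from random bits yields a predictor for that function. If the function encodes a low-degree polynomial, a weak predictor yields a short list of circuits, one of them exact. Everything in this section is known.

\paragraph{Conventions.} Logarithms are binary, $|x|$ is the length of $x$, and $x_{[j]}$ is its $j$-bit prefix. The \trm{density} of a subset of $\bits^m$ is its size divided by $2^m$. A Boolean function has \trm{advantage} $\gamma$ on another if they agree on at least a $1/2+\gamma$ fraction of the inputs. Machines are multitape Turing machines. Size parameters ($n,L,M$) are assumed large enough.

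\subsection{Strings: Complexity and Oracles.}

Fix a universal machine $U$ that simulates $t$ steps of any given machine in $O(t\log t)$ steps, using a constant-length program prefix. Let $\Kt(x)$ be the least $|p|+\log t$ such that $U(p)$ outputs $x$ within $t$ steps. Other choices of $U$, and the bit-by-bit definition of \cite{ABKMR}, change this by $O(\log|x|)$. Our argument tolerates such changes.

Call $R$ a \trm{Kt-oracle} if there are a rational $\rho\in(0,1)$ and a constant $\kappa$ such that, for all long $x$,
\[\Kt(x)>\rho|x|+\kappa\log|x|\ \Rightarrow\ x\in R,\qquad
\Kt(x)<\rho|x|-\kappa\log|x|\ \Rightarrow\ x\notin R.\]
The set $\RK$ is an example. Any estimate of $\Kt$ with logarithmic error gives another.

Fix a Kt-oracle $R$. For an integer $\theta\ge\rho|x|$, say that $x$ \trm{passes} $\theta$ if $x$, padded with zeros to length $\lfloor\theta/\rho\rfloor$, lies in $R$. For some constant $c_0$ and all large $\theta$:
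\begin{equation}\label{pass}
\begin{array}{l}
x\text{ passes }\theta\text{ if every extension of $x$ has }\Kt>\theta+c_0\log\theta;\\
x\text{ fails }\theta\text{ if }\Kt(x)<\theta-c_0\log\theta.
\end{array}
\end{equation}

The next fact applies to every Kt-oracle.

\begin{fact}[\cite{TV,ABKMR}]\label{pspace}
If $R$ contains at least half of the strings of each large length, and $\Kt(x)\ge|x|^{1/2}$ for all long $x\in R$, then $\PSPACE\subseteq\BPP^R$.
\end{fact}

\subsection{Sets: Mixing and Extraction.}

The following is the expander mixing lemma for the small-bias sets of \cite{NN}.

\begin{fact}\label{bias}
In time $(m/\eta)^{O(1)}$ one can list an \trm{$\eta$-biased} set $\Sigma\subseteq\bits^m$. If the densities of $Y,A\subseteq\bits^m$ have product above $\eta^2$, then $y\oplus\sigma\in A$ for some $y\in Y$ and $\sigma\in\Sigma$.
\end{fact}

Consider polynomial-time maps $E_s(x)$, $x\in\bits^M$, that are $\FF_2$-linear in $x$ for each seed $s$. Let $s$ be uniform and let $X$ be any independent source of min-entropy at least $k$. We call $E$ a \trm{$k$-extractor} with error $\delta$ if $(s,E_s(X))$ is always $\delta$-close to uniform in statistical distance. Its \trm{loss} is $k$ minus its output length. We call $E$ a \trm{$k$-condenser} with error $\delta$ if $(s,E_s(X))$ is always $\delta$-close to a pair $(s,X')$ in which $X'$ has min-entropy at least $k$ given each $s$.

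\begin{fact}[\cite{RRV,GUV}; see \cite{Cher} for linearity]\label{ext}
For each constant $\delta>0$ and all $k\le M$ there are a $k$-extractor with seed length and loss $O(\log^3M)$, and a $k$-condenser with seed length $O(\log M)$ and output length $2k+O(\log M)$. Both have error $\delta$.
\end{fact}

We need two consequences, both with error $1/8$ and loss $O(\log M)$:
\begin{itemize}
\item[(E1)] for $k\le\log^4M$, a $k$-extractor with seed length $O(\log M)$;
\item[(E2)] for every $k\le M$, a $k$-extractor with seed length $O(\log^3M)$.
\end{itemize}
Take $\delta=1/32$. For (E1), condense to $(\log M)^{O(1)}$ bits and then extract. The second step has seed length and loss $O((\log\log M)^3)$, and the total error is $2\delta$. For (E2), follow \cite{WZ}. First extract $m=k-O(\log^3M)$ bits. Given these bits and the seed, $X$ has min-entropy at least $k-m-5$, except with probability $\delta$. Extract that remainder from $X$ by (E1), with a fresh seed. The total error is $4\delta$.

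\subsection{Functions: Prediction and Decoding.}

\begin{fact}[\cite{Yao}]\label{yao}
Let $D$ be a test on tuples $(z_1,\dots,z_k,b_1,\dots,b_k,\omega)$ and let $f$ be a Boolean function. Suppose the acceptance probability of $D$ on a uniform tuple drops by at least $\delta$ when each bit $b_j$ is replaced by $f(z_j)$. Choose $i\le k$ and a tuple uniformly, and replace $b_j$ by $f(z_j)$ for $j<i$. Let $\varphi(z)=b_i$ if $D$ rejects this tuple with $z$ in place of $z_i$, and $\varphi(z)=1-b_i$ otherwise. With probability at least $\delta/k$, the \trm{predictor} $\varphi$ has advantage $\delta/2k$ on $f$.
\end{fact}

Indeed, let $p_i$ be the acceptance probability when the first $i$ bits are true values. For a given $i$ the expected agreement of $\varphi$ with $f$ is $1/2+p_{i-1}-p_i$. Averaged over $i$, this is at least $1/2+\delta/k$.

\begin{fact}[\cite{STV}]\label{stv}
There are a constant $c$ and a randomized algorithm with the following property. Given oracle access to $g:\FF^m\to\FF$, a degree $d$, and $\varepsilon\ge c\sqrt{d/|\FF|}$, it lists randomized $g$-oracle circuits in time $(md|\FF|/\varepsilon)^{O(1)}$. Each polynomial of total degree at most $d$ that agrees with $g$ on an $\varepsilon$ fraction of points is, with high probability, computed everywhere by one of them.
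\end{fact}

Repetition makes the failure probability exponentially small. We may then fix the circuits' coins at random and regard them as deterministic.

\section{Deep Strings.}

A string computed from $L$ bits in time $2^aL^{O(1)}$ has complexity at most $L+a+O(\log L)$. This bound can be attained for almost all inputs.

\begin{prp}\label{deep}
There is an algorithm that, given $a\le L$ and $y\in\bits^L$, runs in time $2^aL^{O(1)}$ and outputs a string $F_a(y)$ consisting of $y$ and $O((a+\log L)^2)$ further bits. The output length depends only on $a$ and $L$. For all but a $1/L$ fraction of $y$, every extension of $F_a(y)$ has $\Kt>L+a$.
\end{prp}

The proof uses two lemmas. A \trm{node} is a triple $(c,j,b)$ with a \trm{pointer} $c\in\bits^M$, a \trm{phase} $j\in\{1,\dots,B\}$ and a bit $b$. The number $B=O(M^2)$ is fixed in the proof of the first lemma.

\begin{lem}\label{order}
For every map $T$ from $\bits^M$ to nodes, there are a total preorder $\preceq$ on nodes and a map $\up$ from $\bits^M$ to nodes such that, for all $c$, the node $\up(c)$ has pointer $c$ and $\up(c)\succ T(c)$. Both $\preceq$ and $\up$ are computed by fixed algorithms in time $M^{O(1)}$ with oracle $T$.
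\end{lem}

\begin{lem}\label{graph}
For $L\le M\le3L$ there are $W\le2^{M-L}L^{O(1)}$ and a map $\Gamma:\bits^L\times\{1,\dots,W\}\to\bits^M$, computable in time $L^{O(1)}$, with the following property. If $Y\subseteq\bits^L$ and $Z\subseteq\bits^M$ each have at least $2^L/L^3$ elements, then $\Gamma(y,w)\in Z$ for some $y\in Y$ and some $w$.
\end{lem}

We first deduce Proposition~\ref{deep}. The idea is that each seed inspects some programs and outdoes the best output it sees.

Put $e=\lceil\log L\rceil+1$. For each $\ell$ with $L-e\le\ell\le L+a$, apply Lemma~\ref{graph} with $M=\ell+e$ to get $\Gamma_\ell$ and $W_\ell$. The output of $F_a$ has a fixed format: $y$, followed by one field $(w,j,b)$ for each $\ell$. This field \trm{represents} the node $(\Gamma_\ell(y,w),j,b)$. There are $a+e+1$ fields, each of width $a+O(\log L)$.

To define $T_\ell(c)$, run $U$ on $c_{[\ell]}$ for $2^{L+a-\ell}$ steps. If it halts and its output begins with a string in our format, let $T_\ell(c)$ be the node represented by field $\ell$ of that string. Otherwise let it be a fixed default node. Take $\preceq$ and $\up$ for $T_\ell$ from Lemma~\ref{order}.

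On input $y$, for each $\ell$, the algorithm finds a $w$ for which $T_\ell(\Gamma_\ell(y,w))$ is $\preceq$-greatest. It fills field $\ell$ so that it represents $x_\ell(y)=\up(\Gamma_\ell(y,w))$. This takes time $W_\ell\,2^{L+a-\ell}L^{O(1)}=2^aL^{O(1)}$, and it ensures
\begin{equation}\label{beat}
x_\ell(y)\succ T_\ell(\Gamma_\ell(y,w'))\quad\text{for all }w'.
\end{equation}

Suppose an extension of $F_a(y)$ has $\Kt\le L+a$. Then some program of a length $\ell\le L+a$ prints it within $2^{L+a-\ell}$ steps. A program serves at most one $y$, so lengths $\ell<L-e$ account for at most $2^L/2L$ seeds.

For any other $\ell$, let $Y_\ell$ be the set of seeds having such a program. Padding the programs with zeros gives distinct strings $c_y$, $y\in Y_\ell$, with $T_\ell(c_y)=x_\ell(y)$. Put $N=\lceil2^L/L^3\rceil$ and suppose $|Y_\ell|\ge2N$. Sort $Y_\ell$ by $x_\ell(y)$. Let $Y$ consist of its lowest $N$ seeds, and let $Z$ consist of the strings $c_{y'}$ for its highest $N$ seeds $y'$. By Lemma~\ref{graph}, $\Gamma_\ell(y,w')=c_{y'}$ for some low $y$, high $y'$ and $w'$. Now (\ref{beat}) gives $x_\ell(y)\succ x_\ell(y')$, contradicting the sorting.

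So $|Y_\ell|<2N$. There are at most $2L$ values of $\ell$, and $2^L/2L+4LN\le2^L/L$. \qed

\subsection{The Order.}

The tree below is that of \cite{GGM}, used for diagonalization as in \cite{Jer,Kor,CHR}. Describing a partial traversal by one path is due to \cite{Li}, and ordering such descriptions linearly to \cite{KP}. We add an explicit step upward, and arrange that its result consists of a pointer and only $O(\log M)$ other bits.

\paragraph{Proof of Lemma~\ref{order}:} A \trm{state} is a tuple $\xi=(v;r_1,\dots,r_i;r)$, where $0\le i\le M$, $v\in\bits^i$, and $r_1,\dots,r_i,r\in\bits^M$. Encode states by strings of a fixed length $B=O(M^2)$, reading malformed strings as a default state.

\medskip\noindent{\em Step 1: states.} Given any $S:\bits^M\to\bits^B$, we construct a total preorder on states and a map $\nxt$ with $\nxt(c)\succ S(c)$ for all $c$. Both will be computable in time $M^{O(1)}$ with oracle $S$.

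If $S(c)=(v;r_1,\dots,r_i;r)$, put $c\cdot1=r$. Put $c\cdot0=r_i$ if $v$ ends in $1$, and $c\cdot0=r$ otherwise. For a string $u$, define $c\cdot u$ by applying its bits in turn. Think of the complete binary tree of depth $M$: a label $r$ at vertex $v$ induces the label $r\cdot u$ at vertex $vu$. Define strings
\[\key_v(r)=\begin{cases}
r\oplus(v\cdot v)&\text{if }|v|=M,\\
\key_{v0}(r\cdot0)\ \key_{v1}(r\cdot1)\ r&\text{if }|v|<M.\end{cases}\]
In $v\cdot v$ the first $v$ is read as a label and the second as a path. The string $\key_v(r)$ has one $M$-bit block for each vertex of the subtree at $v$, in postorder. Its last block determines $r$.

The key of a state $\xi$ is the concatenation of the strings $\key_{v_{[j-1]}0}(r_j)$, over the $j$ with $v_j=1$ in increasing order, followed by $\key_v(r)$. It has one block for each vertex up to $v$ in the postorder of the whole tree. Order states by their keys lexicographically, a proper prefix being smaller.

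Keys are long, but they can be compared quickly. Take $r\ne r'$ at the same vertex $v$. At a leaf, compare the keys directly. Otherwise descend to $v0$ if $r\cdot0\ne r'\cdot0$. Failing that, descend to $v1$ if $r\cdot1\ne r'\cdot1$. Failing both, compare $r$ with $r'$. This takes $O(M)$ calls to $S$.

Now take two states, the first having a key no longer than the second. Each of the at most $M+1$ subtrees listed in the first key lies inside a subtree listed in the second. Its label in the second state is found by following a path. Compare these subtrees in turn. If all agree, the first key is a prefix of the second.

To define $\nxt(c)$, let $S(c)=\xi=(v;r_1,\dots,r_i;r)$.
\begin{itemize}
\item If $i\ge1$, put $\nxt(c)=(v_{[i-1]};r_1,\dots,r_{i-1};c)$. By the definition of $c\cdot0$ and $c\cdot1$, its key properly extends the key of $\xi$.
\item If $i=0$, the key of $\xi$ lists the whole tree with root label $r$. The leaf $r$ has label $r\cdot r$, so its block is $0^M$. Let $\nxt(c)$ be the state at this leaf with $r_j=r\cdot(r_{[j-1]}0)$ for $j\le M$, and with last entry the bitwise complement of $r\cdot r$. The two keys agree before this leaf, where the new key has $1^M$.
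\end{itemize}
In both cases $\nxt(c)\succ S(c)$.

\medskip\noindent{\em Step 2: nodes.} We write states one bit at a time along a linked list. For a node $x$, let $x_0=x$, and let $x_{i+1}$ be $T$ applied to the pointer of $x_i$. Let $\word_j(x)$ consist of the bits of $x_{j-1},\dots,x_0$, in this order. Apply Step 1 to $S(c)=\word_B(T(c))$.

The \trm{anchor} of a node $x$ of phase $j$ is the pointer of $x_{j-1}$. Call $x$, with anchor $c'$, \trm{valid} if $\word_j(x)$ is a prefix of $\nxt(c')$. All invalid nodes are tied at the bottom of our preorder. Valid nodes are compared first by the state $S(c')$ and then by phase.

To define $\up(c)$, let $x=T(c)$ have phase $j$ and anchor $c'$.
\begin{itemize}
\item If $x$ is valid and $j<B$, put $\up(c)=(c,j+1,b)$, where $b$ is bit $j+1$ of $\nxt(c')$. This node is valid, has the same anchor, and has a larger phase.
\item Otherwise put $\up(c)=(c,1,b)$, where $b$ is the first bit of $\nxt(c)$. This node is valid and has anchor $c$. It exceeds $x$ if $x$ is invalid. If $x$ is valid and $j=B$, then $S(c)=\word_B(x)=\nxt(c')\succ S(c')$, so again it exceeds $x$. \qed
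\end{itemize}

\subsection{The Graph.}

We follow the disperser construction of \cite{TUZ}. Linear components let us traverse its edges backward.

\paragraph{Proof of Lemma~\ref{graph}:} Put $k=L-\lceil3\log L\rceil$. Let $d=O(\log^3M)$ bound the seed length in (E2), and let $\Delta=O(\log M)$ bound the losses in (E1) and (E2). Put
\[k_2=d+\Delta,\qquad k_1=k-k_2-1-\lceil\log M\rceil,\qquad k'=d+k_1-\Delta=L-O(\log L).\]
Let $E$ be a $k_2$-extractor from (E1) with $d$ output bits. Let $E'$ be a $k_1$-extractor from (E2) with $d$ seed bits and $k_1-\Delta$ output bits. For each seed $s$ of $E$ and each $j<M$, define $h_{s,j}:\bits^M\to\bits^{k'}$ by
\[h_{s,j}(x)=\big(v,\ E'_v(x_{[j]}0^{M-j})\big),\qquad\text{where }v=E_s(x).\]
There are $L^{O(1)}$ such maps. The preimage of any value is the solution set of a linear system, so its $i$-th point can be computed in polynomial time.

We claim that if $|Z|\ge2^k$, then some $h_{s,j}(Z)$ has density at least $3/4$. For $z\in Z$, let $j(z)<M$ be the largest $j$ such that $z_{[j]}$ has at least $2^{k_2}$ extensions in $Z$. Choose a value $j$ taken by at least $|Z|/M$ strings. Fewer than $2^{k_2+1}$ of these strings share any one $j$-bit prefix, since each of their $(j+1)$-bit prefixes has fewer than $2^{k_2}$ extensions. So at least $2^{k_1}$ prefixes of length $j$ have $2^{k_2}$ or more extensions in $Z$.

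Let $X_1$ be a uniform such prefix, and let $X$ be a uniform extension of it in $Z$. Given $X_1$, the pair $(s,E_s(X))$ is $1/8$-close to uniform. Hence $(s,h_{s,j}(X))$ is $1/4$-close to uniform. Some $s$ therefore satisfies the claim.

Let $\Sigma\subseteq\bits^L$ be $L^{-2}$-biased. Let $\Gamma(y,\cdot)$ list, for all $s$, $j$ and $\sigma\in\Sigma$, the first $2^{M-k'+3}$ points of $h_{s,j}^{-1}((y\oplus\sigma)_{[k']})$. Missing points are replaced by $0^M$. This gives the required $W$.

For each map, at most $1/8$ of the values have more than $2^{M-k'+3}$ preimages. Take the map given by the claim. Let $A\subseteq\bits^L$ consist of the strings whose $k'$-bit prefix has at most that many preimages, one of them in $Z$. Then $A$ has density at least $1/2$. Since $L^{-3}/2>L^{-4}$, Fact~\ref{bias} gives $y\in Y$ and $\sigma\in\Sigma$ with $y\oplus\sigma\in A$. \qed

\section{Checked Answers.}

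The reduction will learn computations only roughly, so it must recognize its own mistakes. The usual algebraic proofs \cite{LFKN,BFL} allow this. We give the construction because we need each proof bit to cost no more than the computation itself, up to a factor polynomial in $n$.

Call a machine $A$ \trm{timely} if, on inputs $(n,a,u)$ with $a\le n$ and $|u|\le2n^3$, it halts in time $2^an^{O(1)}$. Put $q=2^{\lceil20\log n\rceil}$ and $\lambda=(11n+1)\log q=O(n\log n)$. These numbers do not depend on $A$.

\begin{lem}\label{read}
For each timely $A$ there are functions $\pi_u:\bits^\lambda\to\bits$, depending also on $n$ and $a$, and a randomized $R$-oracle procedure $\Read$, such that:
\begin{enumerate}
\item The bit $\pi_u(z)$ is computable from $n,a,u,z$ in time $2^an^{O(1)}$.
\item Given $n,a,u$, an index $i$ and an $R$-oracle circuit $\varphi$, $\Read$ runs in time polynomial in $n$ and the size of $\varphi$. Except with probability $2^{-n^4}$, it returns either bit $i$ of $A(n,a,u)$ or $\bot$, and it returns the bit if $\varphi$ has advantage $n^{-3}$ on $\pi_u$.
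\end{enumerate}
\end{lem}

\paragraph{Proof.} Work in the field $\FF$ of size $q$. The oblivious simulation of \cite{PF} turns the computation into a circuit of constants and NAND gates. Its gates are indexed by $g\in\bits^m$, where $m=a+O(\log n)\le2n$. Their values satisfy
\begin{equation}\label{gate}
V(g)=\alpha(g)+\beta(g)\,V(l(g))\,V(r(g)).
\end{equation}
Here $\alpha(g),\beta(g)$ are bits, and $l(g),r(g)<g$ whenever $\beta(g)=1$. The tables of $V,\alpha,\beta,l,r$ can be printed in time $2^an^{O(1)}$. The functions $\alpha,\beta,l,r$, and the index of the gate holding output bit $i$, are computable in space $n^{O(1)}$, because the head movements do not depend on the data.

\medskip\noindent{\em The proof string.} Let $\eq(z,g)=\prod_j(z_jg_j+(1-z_j)(1-g_j))$. Let $\tilde V$ and $\tilde\alpha$ be the multilinear extensions of $V$ and $\alpha$. For $z\in\FF^m$, $w=(w',w'')\in\FF^{2m}$ and $0\le j\le2m$, put
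\begin{align*}
H(z,w)&=\sum_g\beta(g)\,\eq(z,g)\,\eq(w',l(g))\,\eq(w'',r(g)),\\
S_j(z,w_1,\dots,w_j)&=\sum_{w_{j+1},\dots,w_{2m}\in\bits}H(z,w)\,\tilde V(w')\,\tilde V(w'').
\end{align*}
By (\ref{gate}) and multilinearity, $S_0=\tilde V-\tilde\alpha$. With new variables $t,t_0,\dots,t_{2m}$, define
\[P_u=t\,\tilde V(z)+\sum_jt_jS_j.\]
This polynomial has total degree at most $11n$. After adding dummy variables, it has exactly $11n$ variables. For $x\in\FF^{11n}$ and $x'\in\bits^{\log q}$, let $\pi_u(x,x')$ be the inner product modulo $2$ of $x'$ with the bits of $P_u(x)$.

To evaluate $S_j$, substitute the definition of $H$. For each $g$, only the Boolean suffix $w_{j+1},\dots,w_{2m}$ that matches the end of $l(g)r(g)$ contributes. So there are $2^m$ terms. Their factors $\tilde V(w')$ and $\tilde V(w'')$ come from two tables of $\tilde V$, each with some initial variables fixed and the rest Boolean. Each table is computed in at most $m$ passes over $V$, and its entries are matched to the gates by sorting. This proves item 1.

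\medskip\noindent{\em Checking.} Given any circuit claimed to compute $P_u$, we can read from it claimed values of $\tilde V$ and of each $S_j$. Apply the multilinearity test of \cite{BFL,FGLSS} to the claimed $\tilde V$. It accepts multilinear functions. With overwhelming probability it rejects functions that differ from every multilinear function on more than a $1/10m$ fraction of points. So we may assume that the claimed $\tilde V$ is this close to a multilinear $V^*$. Interpolation along random lines then evaluates $V^*$ anywhere.

Choose $z$ at random, and run the sum-check protocol of \cite{LFKN} on the claim
\[V^*(z)-\tilde\alpha(z)=\sum_{w\in\bits^{2m}}H(z,w)\,V^*(w')\,V^*(w'').\]
The quadratic message of round $j$ is interpolated from three claimed values of $S_j$. The values of $H$ and $\tilde\alpha$ needed by the verifier are computable in polynomial space, so Fact~\ref{pspace} supplies them.

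The true $P_u$ passes. If $V^*\ne\tilde V$, the displayed identity fails at the first gate $z$ where they differ. It then holds for at most an $m/q$ fraction of $z\in\FF^m$, and sum-check accepts a false claim with probability at most $4m/q$. Repeat the check polynomially many times. If every run accepts, return the value of $V^*$ at the requested output gate. Otherwise return $\bot$.

\medskip\noindent{\em Decoding.} Suppose $\varphi$ has advantage $\gamma=n^{-3}$ on $\pi_u$. For each $x$, list by exhaustive search the field elements whose inner-product function is predicted by $\varphi(x,\cdot)$ with advantage $\gamma/2$. By Parseval's identity there are at most $\gamma^{-2}$ of them. The list contains $P_u(x)$ for at least a $\gamma$ fraction of $x$. So for some $j\le\gamma^{-2}$, the $j$-th element of the list equals $P_u(x)$ on a fraction $\gamma^3=n^{-9}$ of points.

This exceeds $c\sqrt{11n/q}$. $\Read$ applies Fact~\ref{stv} for every $j$, checks each resulting circuit as above, and returns the first answer other than $\bot$, if there is one. Polynomial repetition brings the total error below $2^{-n^4}$. \qed

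\section{The Reduction.}

\begin{thr}\label{main}
For every Kt-oracle $R$, $\EXP\subseteq\BPP^R$. If also $R\in\EXP$, then $\EXP=\ZPP^R$. In particular, $\EXP=\ZPP^{\RK}=\ZPP^{\MKtP}$.
\end{thr}

Learning one level from the previous one is the scheme of \cite{IW,TV}. There the levels come from downward self-reducibility, which confines the scheme to $\PSPACE$. Here they come from Proposition~\ref{deep}. The first stage below uses the direct product generator of \cite{Hir}. The second uses the passage from refutation to learning in \cite{Vad}.

\paragraph{Proof.} For $0\le a\le n$ put $L_a=n^3+(n-a)n^2$. From now on $F_a$ acts on seeds of length $L_a$. Define
\[\theta_a=L_a+a-\lceil c_0\log(3n^3)\rceil,\qquad
G_a=\{y\in\bits^{L_a}:F_a(y)\text{ passes }\theta_a\}.\]
This makes sense because $|F_a(y)|=L_a+O(n^2)\le\theta_a/\rho$. By (\ref{pass}) and Proposition~\ref{deep}, $G_a$ has density at least $1-n^{-3}$.

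An \trm{$a$-test} is a deterministic $R$-oracle circuit that accepts a subset of $G_a$ of density at least $n^{-2}$. Since $F_0$ runs in polynomial time, we can construct a $0$-test directly. We show that an $a$-test gives access to computations of length $2^an^{O(1)}$, and then use this access to build an $(a+1)$-test.

\medskip\noindent{\em Stage 1: using a test.} Let $A$ be a fixed timely machine, let $m\le L_a-n^2/2$, and let $D$ be an $a$-test. We give a procedure that, on input $u\in\bits^m$ and $i$, returns bit $i$ of $A(n,a,u)$ or $\bot$. It returns the bit for all $u$ in a set of density at least $n^{-2}/2$. It runs in time polynomial in $n$ and the size of $D$, and errs with probability at most $2^{-n}$.

Let $k=\lceil c_1\log n\rceil$, with $c_1$ chosen below. Since $k(\lambda+1)\le n^2/2$, we can parse $y\in\bits^{L_a}$ as
\[y=(u,z_1,\dots,z_k,b_1,\dots,b_k,\omega),\qquad z_j\in\bits^\lambda,\quad b_j\in\bits.\]
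Suppose $b_j=\pi_u(z_j)$ for all $j$. Then $y$, and hence $F_a(y)$, can be computed in time $2^an^{O(1)}$ from the other $L_a-k$ bits and the parameters $n,a,m,k$. Thus
\[\Kt(F_a(y))\le L_a-k+a+O(\log n).\]
The two computations have their running times added, so the term $a$ appears only once. The constant in $O(\log n)$ does not depend on $c_1$, since $k\le n$. Choose $c_1$ so large that, by (\ref{pass}), $F_a(y)$ fails $\theta_a$. Then $D$ rejects every such $y$.

Call $u$ \trm{good} if $D$ accepts a uniform extension of $u$ with probability at least $\delta=n^{-2}/2$. The good strings have density at least $n^{-2}/2$. For good $u$, apply Fact~\ref{yao} to $\pi_u$, guessing the at most $k$ true values that it requires. With probability at least $2^{-k}\delta/k=n^{-O(1)}$, we get a predictor with advantage $\delta/2k\ge n^{-3}$. Our procedure generates polynomially many such predictors, runs $\Read$ on each, and returns the first answer other than $\bot$, if there is one. Lemma~\ref{read} gives the stated guarantees.

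\medskip\noindent{\em Stage 2: building the next test.} Let $a<n$ and let an $a$-test $D$ be given. Apply Lemma~\ref{read} to the algorithm of Proposition~\ref{deep}, with parameter $a+1$ and inputs $y\in\bits^{L_{a+1}}$. Put $f(y,z)=\pi_y(z)$. This is a Boolean function of $m=L_{a+1}+\lambda\le L_a-n^2/2$ bits, computable in time $2^an^{O(1)}$.

First we evaluate $f$ almost everywhere. Let $\Sigma\subseteq\bits^m$ be $n^{-3}$-biased. Let $A$ be the timely machine that on $u\in\bits^m$ prints the bits $f(u\oplus\sigma)$, $\sigma\in\Sigma$. To find $f(w)$, use Stage 1 to request, for each $\sigma$, the bit indexed by $\sigma$ in $A(n,a,w\oplus\sigma)$. This succeeds if some $w\oplus\sigma$ is good. By Fact~\ref{bias}, the remaining $w$ have density at most $2n^{-4}$.

Next we learn $f$ weakly. Put $K=3n$, and consider the test of whether
\[(w_1,\dots,w_K,b_1,\dots,b_K),\qquad w_j\in\bits^m,\quad b_j\in\bits,\]
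passes $\theta=Km+2n$. The length $Km+3n$ is below $\theta/\rho$. By counting programs and (\ref{pass}), a uniform tuple passes with probability at least $1/2$. If all $b_j=f(w_j)$, the tuple has complexity at most $Km+a+O(\log n)$, so it fails.

By Fact~\ref{yao}, with probability at least $1/6n$ the resulting predictor has advantage $1/12n$ on $f$. Building it requires the values of $f$ at fewer than $3n$ uniform points. We fail to obtain them with probability $O(n^{-3})$, and in that case discard the trial. So each trial succeeds with probability at least $1/7n$. Make $n^3$ independent trials. Except with probability $2^{-n}$, some predictor $\varphi$ in the resulting list has advantage $1/12n$. For at least a $1/12n$ fraction of $y$, the function $\varphi(y,\cdot)$ then has advantage $1/24n\ge n^{-3}$ on $\pi_y$.

The new test $D'$ works as follows. On input $y$, it runs $\Read$ with each $\varphi(y,\cdot)$ in the list, for each bit of $F_{a+1}(y)$. It accepts if it obtains all the bits and the resulting string passes $\theta_{a+1}$. Fix the coins of $\Read$ at random. There are at most $2^{2n^3}$ inputs $y$, so except with probability $2^{-n}$ no call to $\Read$ errs on any of them. Then $D'$ accepts only members of $G_{a+1}$, and it accepts a set of density at least $1/12n-n^{-3}\ge n^{-2}$. So $D'$ is an $(a+1)$-test.

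Each predictor consists of a stored tuple and a single query to $R$. It does not call $D$. Hence the size of $D'$ is bounded by a fixed polynomial in $n$, independent of $a$ and $D$. The same machines and constants serve for all $a$. So $n$ rounds take polynomial time, and produce an $n$-test except with exponentially small probability.

\medskip\noindent{\em Stage 3: the answer.} By padding, it suffices to decide a language whose membership problem takes time $O(2^{|x|})$. Given $x$, put $n=2|x|$ and build an $n$-test. Let $A$ be a timely machine that, for $a=n$, prints the language's truth table on inputs of length $n/2$. Apply Stage 1 with $m=0$. The set of good strings has positive density, so the empty string is good. We can therefore read the bit indexed by $x$. This proves $\EXP\subseteq\BPP^R$.

The error is removed as in \cite{ABKMR}. Let $R\in\EXP$. Draw a random string $r$ whose length is a sufficiently large polynomial in $|x|$ and a power of two. Give up unless $r\in R$, which holds with probability at least $1/2$. An $R$-oracle circuit of size $s$ with truth table $r$ would give $\Kt(r)\le(s+\log|r|)^{O(1)}$. So $r$ requires $R$-oracle circuits of size $|r|^{\Omega(1)}$. By \cite{KvM}, such a truth table yields a polynomial-time generator with logarithmic seed length that fools $R$-oracle circuits of size $|r|^{\Omega(1)}$. Trying all its seeds makes our algorithm errorless.

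Thus $\EXP\subseteq\ZPP^R\subseteq\EXP$. Finally, $\RK$ reduces to $\MKtP$, and both lie in $\EXP$. \qed

\medskip
The lexicographically first optimal program for a string can be found in exponential time and has linear length. So Theorem~\ref{main} implies

\begin{cor}\label{search}
With oracle $\RK$, one can compute $\Kt(x)$ exactly, and find a program attaining it, with zero error in expected polynomial time.
\end{cor}

(Search-to-decision reductions for related measures, under assumptions or with weaker guarantees, appear in \cite{HKLO,MP}.) Replacing the oracle by an algorithm gives

\begin{cor}\label{time}
Let $t$ be nondecreasing and time-constructible. If $\MKtP\in\BPTIME(t)$, then $\EXP\subseteq\bigcup_c\BPTIME(n^c\,t(n^c))$. In particular, $\MKtP$ has bounded-error algorithms running in time $2^{n^\varepsilon}$ for every $\varepsilon>0$ if and only if every language in $\EXP$ does.
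\end{cor}

\section{What the Reduction Spends.}

The reduction relies on three resources.
\begin{enumerate}
\item {\em Precision.} Stage 1 guesses a number of bits proportional to the total slack in our estimates of $\Kt$. This is why Proposition~\ref{deep} and the oracle must both be accurate to $O(\log n)$. We claim nothing about oracles that approximate $\Kt$ only within a constant factor.
\item {\em Adaptivity.} The queries of each round are built from answers in the preceding rounds.
\item {\em Randomness.} Each round shortens the seed by $n^2$ bits and gains one bit of depth. The quantity $L_a+a$ never grows. So the process converts randomness into depth, and does not create strings of high $\Kt$ from nothing.
\end{enumerate}
We do not obtain a deterministic reduction. Since $\mathrm P\ne\EXP$, one would imply $\MKtP\notin\mathrm P$, a question that goes back to \cite{ABKMR} (see also \cite{GHLLO}).

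\end{document}
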